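# Random petal knots are hyperbolic and have quadratic crossing number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every knot has a petal projection, and so is described by a single permutation. We prove that the knot of a uniformly random permutation of size $n$ is hyperbolic with probability tending to one, that its crossing number has order $n^2$, and that its genus has order $n^{3/2}$. All three results come from one structure theorem for singular surfaces.

## 1. Introduction

Adams et al. [1] proved that every knot has a projection with a single multi-crossing and no nested loops. Such a petal diagram has an odd number $n$ of strands and is determined by the permutation of their heights. Let $K_n$ be the knot of a uniformly random permutation. This is the Petaluma model of Even-Zohar, Hass, Linial and Nowik [10].

To my knowledge, the best previous results on the typical knot $K_n$ are these.

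- The crossing number satisfies $\operatorname{cr}(K_n)\le n^2/4$ [2].
- The Casson invariant $c_2(K_n)$ has mean of order $n^2$ and second moment of order $n^4$ [10]. Since $|c_2|\le \operatorname{cr}^2/8$ [18], the crossing number is at least linear in $n$ with probability bounded away from zero.
- Each fixed knot occurs with probability $O(n^{-1/10})$ [11].

Hyperbolicity has been expected on experimental grounds (see [3, 8]), but even primeness was unproved. Cohen and Ville [5] recently called the distribution of the crossing number an open and difficult question. Hyperbolicity is known in the different setting of long random braids on a fixed number of strands [15].

We write *whp* for "with probability tending to 1 as $n\to\infty$".

**Theorem 1.**

(a) Whp $K_n$ is hyperbolic.

(b) There is $\kappa>0$ such that whp $\kappa n^2\le \operatorname{cr}(K_n)\le n^2/4$.

(c) For each $\varepsilon>0$ there is $C$ such that, for large $n$, the Seifert genus satisfies $n^{3/2}/C\le g(K_n)\le Cn^{3/2}$ with probability at least $1-\varepsilon$.

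In particular $K_n$ is prime whp. Its petal number $p$ and übercrossing number $\ddot u$ both have order $n$, because $\operatorname{cr}\le\binom{\ddot u}{2}$ and $\ddot u<p$ [1]. So almost every petal diagram is optimal up to a constant factor. We do not determine the hyperbolic volume.

We use the surface tilings of Birman–Menasco [4], Cromwell [6] and Dynnikov [7]. Our surfaces need not be embedded, and we keep the knot fixed. A combinatorial Gauss–Bonnet argument, as in small cancellation theory, shows that a simplified surface runs along the boundary torus except for a part bounded by its topology. For (b) we also use the cone on a diagram, as in [13], and an obstruction from non-crossing matchings, as in [14].

## 2. Generic diagrams

### Notation

Let $A\subset S^3=\mathbb R^3\cup\{\infty\}$ be the $z$-axis together with $\infty$. The *pages* are the open half-planes bounded by $A$, indexed by an angle $\theta\in\mathbb R/\mathbb Z$.

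Let $h:\mathbb Z/n\to\{1,\dots,n\}$ be a bijection. The *pin* of index $i$ is the point of $A$ at height $h(i)$. *Petal* $i$ joins the pins of indices $i$ and $i+1$ in the page $\theta_i=i(n+1)/(2n)$. It runs radially out to radius 1, then vertically, then radially back. The union $K$ of the petals is the knot of the petal diagram [1, §3].

The angles $\theta_i$ are the multiples of $1/n$. We write $\|c-c'\|$ for the angular distance between two petals. A set of angles *contains* a petal if it contains its angle. The two petals at a pin cut $\mathbb R/\mathbb Z$ into two open arcs of lengths $(n\pm1)/(2n)$, the *halves* of the pin. If two pins are not joined by a petal, each half of one contains exactly one petal of the other.

Regard $A$ as a circle of length $n$ with the pins at the integers. The *gaps* between pins are identified with the half-integers, and $r^\pm=r\pm\frac12$. The *length* $|c|$ of a petal is the distance between its ends. A petal *separates* two gaps if its ends do.

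The diagram is *reduced* if no petal has length 1. Then each gap $a$ has four distinct petals: two *upper* ones at the pin $a+\frac12$ and two *lower* ones at $a-\frac12$. Upper and lower petals alternate in angle. The *reach* $\ell_a(c)$ of an upper petal is the distance travelled upward from $a+\frac12$ to its *far end*. For a lower petal we travel downward from $a-\frac12$.

Throughout, $n$ is large and
$$\Lambda=\log^2n,\qquad \eta=n^{-1/100},\qquad \rho=n^{1/10},\qquad \tau=2\Lambda/\rho .$$
Thus $\tau\ll\eta$ and $\Lambda/\eta\ll\rho$.

A *defect* is a triple $(a,c,c')$, where $c,c'$ are petals of the gap $a$, one upper and one lower in either order, such that
$$\ell_a(c)\le 2n/3,\qquad \ell_a(c)\,\|c-c'\|\le100\Lambda .$$
We call $a$ a *defect gap* and $c$ the *principal* petal. A gap with a petal of reach at most $200\Lambda$ is a defect gap.

A reduced diagram is *generic* if it satisfies the following conditions.

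- **(G1)** If $X,Y$ are disjoint sets of consecutive pins with $|X|\ge k$ and $|Y|\ge n/4$, every angular interval longer than $\Lambda/k$ contains a petal joining $X$ to $Y$.
- **(G2)** No two distinct petals with $\|c-c'\|\le\min(1/3,\,100\Lambda/|c|)$ have ends that can be paired off at distances at most $100\rho$.
- **(G3)** There are at most $n^{1/100}$ defects.

In addition, for each defect $(a,c,c')$:

- **(G4)** Every petal other than $c$ with an end within $100\rho$ of $a$ is longer than $100\rho$.
- **(G5)** If a gap $y\neq a$ has a petal within angle $4\Lambda/|y-a|$ of $c$, the four petals of $y$ are pairwise at least $\eta$ apart. This includes $y=a\pm1$.
- **(G6)** Let $t$ be the pin $a+\frac32$ if $c$ is upper, and $a-\frac32$ if $c$ is lower. The petals at $t$ are at least $\eta$ from all four petals of $a$.
- **(G7)** If there is a defect at another gap within $99\rho$ of $a$, its principal petal is $c$, and $|c|\le\rho$.

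**Lemma 2.** The probability that a uniform $h$ is reduced but not generic tends to 0.

*Proof.* (G1) Assume $|X|=k\ge\Lambda$. Choose $\Theta(n\Lambda/k)$ pairwise disjoint petals in the interval, at most $n/100$ of them, and reveal one end of each. The number of these ends in $X$ is hypergeometric with mean $\Theta(\Lambda)$, so it is $\Omega(\Lambda)$ except with probability $e^{-\Omega(\Lambda)}$. Reveal the other ends one at a time. Each lands in $Y$ with conditional probability at least $1/5$. The failure probability is $e^{-\Omega(\Lambda)}$, and there are polynomially many cases.

(G2) The expected number of petals $c$ of length $d$ is $O(1)$. There are $O(n\Lambda/d)$ candidates for $c'$, none sharing a pin with $c$. Each has suitable ends with probability $O(\rho^2/n^2)$. The sum over $d$ is $o(1)$.

(G3) A given upper and lower petal of $a$ are at angular distance $k/n$ with probability $O(1/n)$, and then form a defect with probability $O(\Lambda/k)$. So $a$ is a defect gap with probability $O(\log^3n/n)$, and the expected number of defects is $O(\log^3 n)$.

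Now condition on the indices of the three pins involved in a defect, namely the two pins of $a$ and the far end of $c$. Call the other pins *free*. It suffices to bound each conditional failure probability by a negative power of $n$.

(G4) Petals with a free end cause failure with probability $O(\rho^2/n)$. The only other candidate joins the far end of $c$ to the other pin of $a$. The expected number of defects with such a petal of length at most $100\rho$ is $O(\rho/n)$, so we may discard them.

(G5), (G6) Every gap $y\ne a$ has a free pin. The $O(1)$ gaps with only one free pin fail with probability $O(\eta)$. Any other gap fails with probability $O(\eta\Lambda/|y-a|)$. The total is $O(\eta\log^3n)$. The pin $t$ is free, so (G6) fails with probability $O(\eta)$.

(G7) Each of the $O(\rho)$ nearby gaps with two free pins is a defect gap with probability $O(\log^3n/n)$. The remaining nearby gaps are covered by (G5). A defect at one of them therefore has principal reach at most $100\Lambda/\eta\le\rho$, and by (G4) its principal petal is $c$. ∎

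**Lemma 3.** It suffices to prove Theorem 1 with each failure event intersected with the event that $h$ is reduced.

*Proof.* Deleting the two pins of a petal of length 1 gives a diagram of the same knot with $n-2$ petals [1, §5]. Let $\mathcal B$ be a set of diagrams of size $n-2$, invariant under cyclic shifts of indices and of heights. At most $2n^2|\mathcal B|$ diagrams of size $n$ reach $\mathcal B$ by one deletion. So this has probability at most $3\,\mathbb P(\mathcal B)$, and $j$ deletions cost a factor of at most $3^j$.

The expected number of petals of length 1 is at most 3. The probability that some deletion creates a new one is $O(1/n)$, and we add such diagrams to the failure set. Suppose the failure sets have probability at most $\varepsilon'+o(1)$, and fix $k$. With probability at least $1-3/k-3^{k+1}\varepsilon'-o(1)$, at most $k$ deletions lead to a reduced diagram outside the failure set. Take $k$ large and then $\varepsilon'$ small. ∎

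From now on the diagram is generic.

### Zones

Call a petal *short* if its length is at most $10\rho$. The *zone* of a defect $(a,c,c')$ is the arc of $A$ spanned by the following gaps. If $c$ is short, with ends $r<s$, take the gaps within $\rho$ of $[r^-,s^+]$. Otherwise take the gaps within $\rho$ of $a$. Inside a zone we use the linear order.

The *posts* of a gap are its two pins and the far ends of those of its petals that have reach at most $10\rho$. Conditions (G4) and (G7) give the following.

- **(Z1)** A zone has length at most $13\rho$ and contains all gaps within $\rho$ of its defect gaps. Distinct zones are more than $70\rho$ apart.
- **(Z2)** A zone $Z$ is of one of two kinds. In the first, $Z$ has length at most $2\rho$, has one defect gap, and meets no short petal. In the second, $Z$ contains the ends $r<s$ of one short petal, its defect gaps are among $r^-,s^+$, and every other petal meeting $Z$ is longer than $100\rho$.
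- **(Z3)** A gap outside $Z$ has no post in $Z$. A gap in $Z$ has only its own pins as posts, except that $s$ is a post of $r^-$ and $r$ is a post of $s^+$.

By (Z2), every petal meeting $Z$, except the short one, has exactly one end in $Z$. We say it *leaves* $Z$.

## 3. Tilings of singular surfaces

We first fix a longitude $\lambda$ on the cylinder of radius $1/4$. For each $j$, its *$j$th horizontal arc* runs positively at height $h(j)+\frac12$ from angle $\theta_{j-1}+\frac1{2n}$ to angle $\theta_j+\frac1{2n}$. Consecutive horizontal arcs are joined by vertical *jumps*, tilted very slightly so that $\lambda$ is positively transverse to the pages. The curve meets each page $(n+1)/2$ times. Shifting $K$ up by $\frac12$, rotating it by $\frac1{2n}$ and pushing it to the cylinder shows that $\lambda$ is homotopic in $S^3\setminus K$ to a parallel of $K$.

We consider generic smooth maps $f:\Sigma\to S^3$ of compact connected oriented surfaces in two situations.

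- **(T)** $\Sigma$ is a torus and $f$ is a $\pi_1$-injective map to $S^3\setminus K$. Put $\beta=0$.
- **(B)** $\Sigma$ has genus $g$ and one boundary circle, mapped to $\lambda$, and $f^{-1}(K)$ consists of $m$ transverse points, the *punctures*. Put $\beta=g+m+n^{1.01}$.

The points of $f^{-1}(A)$ are *vertices*. Each has an intersection sign, and a *label*, the gap containing its image. Away from the vertices, $\theta\circ f$ is a Morse function whose critical values are distinct and are not petal angles. Its level curves are *leaves*.

We replace $f$ by a *minimal* map, keeping the value of $\beta$. In case (T) we range over maps inducing the same homomorphism up to conjugacy. In case (B) we range over surfaces of genus at most $g$ bounded by $\lambda$, and first minimize genus plus number of punctures. In both cases we then minimize the number of vertices, and then the number of critical points.

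*A minimal map has no closed leaves.* A closed leaf in a page without a petal can be cut and capped by discs in that page. By injectivity or minimality, it bounds a disc in $\Sigma$ containing no vertex, no puncture, and exactly one critical point, a centre. The maximal disc of closed leaves around this centre is bounded by one or two separatrix loops of a saddle.

If there are two loops, all three adjacent families of closed leaves bound such discs, and $\Sigma$ is a sphere. If there is one, remap the disc it bounds into the page of the saddle. A small change of $\theta\circ f$ then cancels the centre against the saddle, contradicting minimality.

In case (B), collapse $\partial\Sigma$ to an additional, unlabelled vertex $*$. Regular leaves are now arcs between vertices. The separatrices cut the surface into bands of parallel leaves. Choose one leaf in each band and call it an *edge*. The edges cut the surface into quadrilateral *tiles*, each containing one saddle.

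Each edge has an open interval of angles, swept out by its band. Its length is the *width* of the edge, and the edge *contains* the petals in this interval. The following properties are immediate.

- Around a labelled vertex, the intervals are consecutive and go once around $\mathbb R/\mathbb Z$.
- In a tile, two opposite edges have intervals ending at the saddle angle, and the other two have intervals beginning there.
- Adjacent labelled vertices have opposite signs.

*Adjacent vertices have different labels.* Otherwise choose a leaf joining them in a page without a petal. A disc neighbourhood of the leaf maps into a ball that misses $K$ and meets $A$ in one unknotted arc. Its boundary has linking number zero with $A$, so the disc can be remapped to miss $A$.

An edge is *punctured* if its band contains a puncture. It is *ordinary* if it is unpunctured and does not end at $*$. The *length* of an ordinary edge is the distance between its labels. Since a petal divides its page, we have the basic rule:

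**(S)** An ordinary edge contains no petal that separates its labels.

For example, suppose an edge from $a$ to $b$ contains an upper petal of $a$. Going up from $a$, one then passes both ends of this petal before reaching $b$.

Combining (S) with (G1) gives the width bound:

**(W)** Suppose consecutive ordinary edges at a vertex labelled $a$ end in an arc $B\not\ni a$ of length at most $13\rho$. Then their total width is at most $\Lambda/\operatorname{dist}(a,B)$.

Indeed, apply (G1) to the two arcs between $a$ and $B$.

We now describe the tiles of a torus surrounding $K$. A vertex may be *assigned* to a pin $r$ if it has label $r^\pm$ and valence four, two opposite edges (its *rings*) end at label $r^\mp$, and the other two (its *rungs*) contain the two petals at $r$, one each.

A tile is *standard* if its edges are ordinary and there is a petal $c$, with ends $r,s$, such that:

- its vertices in cyclic order have labels $r^-,r^+,s^-,s^+$ and are assigned to $r,r,s,s$;
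- its edges $r^+s^-$ and $s^+r^-$ contain $c$.

**Theorem 4.** For a generic diagram and a minimal map, vertices can be assigned to pins so that all but $O(\beta)$ tiles are standard. The implied constant is absolute. In case (T) every tile is standard.

Sections 4 and 5 prove this theorem.

## 4. Curvature

The *neighbours* of a corner are the two adjacent corners of its tile. Consider a corner with label $a$.

- It is *sharp* if the labels of its neighbours lie in one zone and no post of $a$ lies between them.
- It is *heavy* if $a$ is a defect gap and the labels of its neighbours lie in the zone of $a$, on opposite sides of $a$.

Give weight 0 to sharp corners and corners at $*$, weight 2 to heavy corners, and weight 1 to all others. The weight of a tile or vertex is the sum over its corners.

**Lemma 5.** Every tile has weight at most 4.

*Proof.* We may assume there is a heavy corner, with zone $Z$. If the opposite corner is at $*$ or is labelled outside $Z$, it has weight 0 by (Z3), and there is no second heavy corner.

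Otherwise all four labels lie in $Z$. The lowest and highest corners are not heavy. By (Z3), the lowest is sharp unless it is at $r^-$, and the highest is sharp unless it is at $s^+$. So a heavy corner at $r^-$ forces the lowest corner to be sharp, and one at $s^+$ forces the highest to be sharp. In a zone without a short petal both are sharp. Finally, two heavy corners with the same label are opposite, and then the other two corners are sharp. ∎

A *run* at a labelled vertex is a maximal sequence of consecutive edges joined by sharp corners. Its interval is the concatenation of theirs, and its *ends* are the labels of their other endpoints. A run with several edges ends in a subarc of one zone, and this subarc contains no post of the vertex.

A run is *double* if it contains at least two of the four petals of its vertex's label. It then contains an upper and a lower one.

Call a labelled vertex *exceptional* if it lies on a punctured edge, or has an edge to $*$ that is double or has width at least $\eta/4$.

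**Lemma 6.** There are $O(\beta)$ exceptional vertices.

*Proof.* There are none in case (T). In case (B) there are at most $g+m$ punctured edges. The edges at $*$ have total width $(n+1)/2$, so $O(n/\eta)$ of them have width at least $\eta/4$.

Consider an unpunctured double edge from label $a$ to $*$, and its leaves at the angles of an upper and a lower petal of $a$. If these leaves end on different horizontal arcs of $\lambda$, the band contains a whole jump. This happens for at most $n$ edges.

Otherwise they end on one horizontal arc, at the height of a gap $b$. There are at most $4n$ such edges with $b=a$. If $b\ne a$, extend the intervening leaves radially to $b$. By (S) and (W), one of the two petals has reach at most $|a-b|$, and their angular distance is at most $\Lambda/|a-b|$. So $a$ is a defect gap. Each petal is contained in $(n+1)/2$ edges at $*$, so (G3) bounds the number of these edges by $O(n^{1.01})$. ∎

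**Lemma 7.** Let $E$ be a double run at a non-exceptional vertex labelled $a$. Then $E$ contains exactly two petals of $a$, and they form a defect $(a,c,c')$. The other two petals of $a$ are at least $\eta$ from $E$. The width of $E$ is at most $2\Lambda/\ell_a(c)$ and at most $(n+1)/(2n)$.

*Proof.* The edges of $E$ are ordinary. Let $B$ be the arc spanned by its ends, and let $p$ be an upper petal in $E$. If the far end of $p$ is not in $B$, then by (S) all of $B$ lies beyond it. If it is in $B$, it is not a post. Then $\ell_a(p)>10\rho$, and (Z2) gives $\ell_a(p)\ge5|B|$. In both cases the upward distance from $a$ to $B$ is at least $\frac45\ell_a(p)$. The same holds downward for a lower petal.

Take an upper and a lower petal in $E$, and call them $c,c'$, with $c$ of smaller reach. The two reaches sum to at most $n+|B|$. By (W), the width of $E$ is at most $2\Lambda/\ell_a(c)$. Hence $(a,c,c')$ is a defect.

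If the width is at most $1/4$, the remaining claims are clear. Otherwise $B$ comes within $4\Lambda$ of $a$, so it lies in the zone $Z$ of $a$. By symmetry assume $c$ is upper. Since $c'$ leaves $Z$, the arc $B$ lies above $a$. Then $c$ has both ends in $Z$, so it is short and $B$ lies beyond its far end.

Thus the pin $t$ of (G6) lies between $a$ and $B$. It is not an end of $c$, as the diagram is reduced, so its petals leave $Z$. By (S), $E$ lies in one half of $t$. The other two petals of $a$ lie in the other half, at least $\eta$ from its endpoints by (G6). ∎

Consequently *every* run at a non-exceptional vertex has width at most $(n+1)/(2n)$, since a wider run would be double.

**Lemma 8.** A non-exceptional labelled vertex has weight at least 4. If its weight is 4, then either it has four runs and no heavy corner, or it is a *tripod*. This means that its label $a$ is a defect gap, with zone $Z$, and it has three runs:

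- a double run $E$ ending outside $Z$;
- a run $E_1$ of width at least $\eta$, containing the other upper petal and ending in $Z$ below $a$;
- a run $E_2$ of width at least $\eta$, containing the other lower petal and ending in $Z$ above $a$.

*Proof.* Only the case of at most three runs needs proof. Then some run $E$ is double. By Lemma 7 the other two petals lie in runs adjacent to $E$ of width at least $\eta$. These runs are distinct, since by Lemma 7 and (G4) a run containing both has width at most $\tau$.

Their edges are ordinary, and by (W) they end in $Z$. Both petals leave $Z$, so (S) gives the stated directions. The corner between $E_1$ and $E_2$ is heavy, so the weight is at least 4. If $E$ ends in $Z$, there is a second heavy corner. ∎

Call a non-exceptional labelled vertex of weight 4 *flat*. If its label is not a defect gap, it has four runs, each containing exactly one of its petals.

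**Lemma 9.** Let $v$ be a flat vertex whose label $a$ is a defect gap, with zone $Z$.

(i) Any two adjacent runs at $v$ have total width at least $\eta/2$.

(ii) Suppose an ordinary edge at $v$ ends in $Z$, has width at least $\frac12-3\tau$, and lies in a half of the first pin it passes. Then it has length 1.

*Proof.* (i) This is clear for a tripod. Otherwise suppose two adjacent runs have total width less than $\eta/2$. The other two each have width at least $\frac12-\eta$, so they end in $Z$. Their common corner is neither sharp nor heavy. Up to symmetry, then, $a=r^-$, one run ends between $r$ and $s$, and the other ends beyond $s$. By (S) they lie in a half of $r$ and a half of $t=r+1$, respectively. By (G6) they miss an interval of length $\eta$, a contradiction.

(ii) By (G5) for $a\pm1$, the edge contains a petal of the second pin in its direction. This petal leaves $Z$, so the edge cannot pass that pin. ∎

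Call a tile *balanced* if it has weight 4 and all its corners of positive weight are at flat vertices. Call it *plain* if, in addition, all four weights are 1.

**Lemma 10.** Let $v$ be a flat vertex, labelled $a$, with a double run $E$ ending outside the zone $Z$ of $a$. Suppose the two edges adjacent to $E$ end at $a-1$ and $a+1$. Then the two tiles between $E$ and these edges are not both plain.

*Proof.* Suppose they are. Let $p$ and $p'$ be the upper and lower petals of $a$ in $E$. Write one tile as $(v,u,z,y)$, with $u$ labelled $a-1$. We also use $y,z$ for the labels. Since the corner at $y$ is not sharp, (Z3) gives $z\notin Z$.

Let $R$ be the run at $y$ containing the edge $yv$. Both $E$ and $R$ have width at most $2\Lambda/|y-a|\le\tau$. Indeed, if $y$ is in a zone, this follows from (W) and (Z1). If not, $E$ is a single edge lying between our two plain tiles, and $R$ is the same edge.

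The next run at $y$, which contains $yz$, has width at least $\eta/3$. If $y$ is a defect gap, this is Lemma 9(i). Otherwise $R$ contains a petal of $y$, so (G5) applies to $y$, and the next run contains another petal of $y$.

By (W), this next run has an end within $3\Lambda/\eta$ of $y$. So there are two cases.

- Neither $y$ nor $z$ is in a zone, and $|y-z|\le3\Lambda/\eta$. Let $I$ be the short arc between them.
- Both are within $3\Lambda/\eta$ of one zone $Z'\neq Z$. Let $I$ be the $3\Lambda/\eta$-neighbourhood of $Z'$.

In both cases $I$ has length at most $14\rho$ and misses the pins of $a$. It contains all ends of any run that has $y$ or $z$ as an end.

The run at $u$ containing $uz$ extends from the saddle angle in the same direction as $E$. It contains a petal of $a-1$, since that is not a defect gap. By (G5), the first such petal in this direction is $p'$. So this run contains $p'$.

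Now $p'$ separates $a$ from $a-1$. By (S) it separates an end of $E$ from an end of the run at $u$. Both are in $I$, so the far end of $p'$ is in $I$.

The other tile similarly places the far end of $p$ in an arc of length at most $14\rho$ containing the ends of $E$. Thus the far ends of $p,p'$ are within $28\rho$, and their near ends are adjacent. They form a defect and $\|p-p'\|\le\tau$. This contradicts (G2). ∎

**Proposition 11.** All but $O(\beta)$ tiles are plain.

*Proof.* A quadrangulation has twice as many edges as tiles. Hence, with $w$ denoting weight,
$$\sum_{\text{vertices}}(w-4)+\sum_{\text{tiles}}(4-w)=-4\chi .$$
The right side is $0$ in case (T) and at most $8g$ in case (B). By Lemmas 5 and 8, negative terms come only from $*$ and exceptional vertices, and each is at least $-4$. By Lemma 6, the positive terms sum to $O(\beta)$. So $O(\beta)$ tiles have weight less than 4, and the non-flat vertices have total weight $O(\beta)$. Therefore only $O(\beta)$ tiles are unbalanced.

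A balanced tile that is not plain has a heavy corner at a tripod, and each tripod has one heavy corner. It remains to show that every tripod $v$ lies on an unbalanced tile.

Suppose all tiles at $v$ are balanced, and use the notation of Lemma 8. By (W), $E$ has width at most $\tau$. So the label of any tripod has two petals within $\tau$ of each other. By (Z2) and (G5), all tripods labelled in $Z$ have label $a$.

Consider a corner at $v$ bordering an edge of $E_1$ or $E_2$, other than the heavy corner. A heavy corner of its tile would be at a tripod labelled in $Z$, hence labelled $a$. It would be our corner or the opposite one. These have the same neighbours, so our corner would be heavy, which it is not. Thus all these tiles are plain.

It follows that $E_1$ and $E_2$ are single edges. Each has width at least $\frac12-2\tau$. Moreover $E_1$ contains no lower petal and $E_2$ no upper petal. By Lemma 9(ii) they end at $a-1$ and $a+1$. This contradicts Lemma 10. ∎

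## 5. Plain regions are standard

Call two tiles adjacent if they share a vertex. We show that a tile is standard if all tiles within a fixed bounded distance of it are plain. This proves Theorem 4: a vertex lies on at most four plain tiles, so by Proposition 11 only $O(\beta)$ tiles fail the hypothesis.

Each step below inspects a bounded neighbourhood. We may therefore assume that every vertex considered is flat and four-valent, and that every corner has weight 1.

**Step 1: tiles in a zone.** Call a tile *local* if two opposite corners are labelled in one zone $Z$. The other two corners are not sharp, so by (Z3) they are labelled in $Z$ too. The lowest and highest corners are not sharp either. Hence $Z$ has a short petal $c$, with ends $r<s$. The tile has an edge $r^-s^+$, and its other two labels lie between $r$ and $s$.

Let $c_2$ be the other petal at $r$, and put $t=r+1$. By (G5) for $r^+$, the petals at $t$ are at least $\eta$ from $c$ and $c_2$.

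Consider the vertex labelled $r^-$. Any corner there with both neighbours in $Z$ belongs to a local tile. So no edge at this vertex goes down within $Z$. By (S), $c_2$ lies in an edge ending outside $Z$. There are at most two such edges, they are adjacent, and each has width at most $\tau$. So they contain no petal at $t$.

By (S), the two petals at $t$ must then lie in edges ending at $r^+$. These edges are different, since each lies in a half of $r$. They are not adjacent, since no corner is sharp. So the four edges end, in cyclic order, at $r^+$, at $s^+$, at $r^+$, and outside $Z$. The second contains $c$ and the fourth contains $c_2$.

The same argument applies at $s^+$. Thus the tile has labels $r^-,r^+,s^-,s^+$.

The gap $r^+$ is not a defect gap, so each edge at its vertex contains exactly one of its four petals. The edge to $r^-$ contains a petal at $t$, so the edge to $s^-$ contains $c$ or $c_2$. Its interval shares an endpoint with that of $r^-s^+$, and neither contains a petal at $t$. So it contains $c$.

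The opposite edge at this vertex contains $c_2$. By what we have just shown, it cannot form a local tile with the edge to $r^-$. So it ends outside $Z$. The fourth edge then has width at least $\eta-\tau$ and ends in $Z$. It forms a local tile with the edge to $s^-$, and hence ends at $r^-$.

The same holds at $s^-$. Thus local tiles are standard, and across each rung of a local tile lies another local tile.

We also note:

$(\ast)$ A tile whose labels are within $200\Lambda$ of one another is local.

Otherwise none of its labels is a defect gap. But one of the two edges at its lowest corner contains an upper petal, which by (S) has reach at most $200\Lambda$. This is a contradiction.

**Step 2: rings and rungs alternate.** Call an edge a *ring* if it has length at most $7\Lambda$ and is not a rung of a local tile. Call the other edges *rungs*. This agrees with Step 1 at vertices of local tiles.

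Let $v$ lie on no local tile. Each edge has width at most $(n+1)/(2n)$, so at least two edges at $v$ have width at least $1/7$. By (W) they are rings. It suffices to show that two rings at $v$ cannot be adjacent.

Suppose they are, in a tile $(u,v,u',x)$. Let $k$ be the distance between the labels of $v$ and $x$. By $(\ast)$, $k>20\Lambda$. By (W), the edges $xu,xu'$ have total width at most $\Lambda/(k-7\Lambda)\le1/13$.

If $x$ were not at a defect gap, these edges would contain an upper and a lower petal of $x$, one of reach at most $k+7\Lambda$. That is a defect. So $x$ is at a defect gap. Its other two edges each have width at least $1/3$, so they end in its zone and span a local tile. By Step 1, one of $xu,xu'$ has length 1, a contradiction.

**Step 3: assigning pins.** We claim that the two rings at a vertex go in the same direction, and that the rungs contain the two petals of the first pin in that direction, one each. We assign the vertex to that pin. We also claim that rings at a defect gap have length 1.

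Step 1 covers vertices of local tiles. At a gap that is not a defect gap, opposite edges contain petals of the same kind. Say the rings contain the lower petals. These have reach greater than $200\Lambda$, so both rings go up, as claimed.

Now take a vertex on no local tile, at a defect gap $a$. Say the principal petal is upper. The rungs end outside the zone, so they have width at most $\tau$. Each ring therefore has width at least $\frac12-3\tau$. A downward ring contains no lower petal, so it has length 1 by Lemma 9(ii).

Suppose an upward ring passes the pin $t$ of (G6). Then it lies in a half of $t$, and the rungs lie within $5\tau$ of the petals at $t$. By (G6) each ring contains a lower and an upper petal of $a$. So both rings go up, and one contains an upper petal that leaves the zone. This contradicts (S). Hence both rings have length 1.

If they go in opposite directions, they lie in halves of the two different pins of $a$. They then miss a closed interval running from an upper to a lower petal. So some rung is double, contrary to Lemma 10. Thus both rings pass the same pin. Its two petals lie in the two narrow rungs, one in each.

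**Step 4: conclusion.** Take a tile that is not local, with rings $pq,p'q'$ and rungs $pp',qq'$. By $(\ast)$, both rungs have length at least $100\Lambda$. Call a petal *parallel* to such a rung if the rung contains it and their ends can be paired off at distances at most $7\Lambda$. By (W) and (G2), a rung has at most one parallel petal.

For each vertex $x$ of the tile, let $c_x$ be the petal of its assigned pin that lies in its rung. The intervals of both rungs extend from the saddle angle in the same direction. Let $c$ be the first of the four petals $c_x$ in this direction, say $c=c_p$. Both rungs contain $c$.

Exactly one end of $c$ lies between $p$ and $q$. Indeed, if both did, $p$ would be at a defect gap, where rings have length 1. So $c$ separates $p$ from $q$, and by (S) it separates $p'$ from $q'$. Hence $c$ is parallel to both rungs.

Thus, for each $x$, the petal parallel to its rung comes no later than $c_x$, counting from this tile. The tile on the other side of the rung is also not local. It gives the same statement counting from the other end of the interval. Therefore $c_x=c$ for all four $x$.

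So $p$ and $q$ are assigned to the same end of $c$, and $p',q'$ to the other. The rings have length 1. By (S), each rung joins gaps on the same side of $c$. The tile is standard, and Theorem 4 is proved. ∎

## 6. Hyperbolicity

Let $N$ be a thin tubular neighbourhood of $K$. Slide each vertex of a standard tile along its gap to $\partial N$, next to its assigned pin. Represent each rung by its leaf in the page of its petal, and each ring by a leaf in a page without a petal.

Each of these leaves maps into a simply connected component of its page minus $K$. So it can be moved there to an arc on $\partial N$ running along the petal or around the pin. Thus, after a homotopy creating no new intersections with $K\cup A$, *the boundary of each standard tile lies on $\partial N$, close to its petal.*

In case (T) the whole 1-skeleton now maps to $\partial N$. Hence every $\mathbb Z^2$ subgroup of the group of a generic diagram is peripheral. By Thurston's theorem [19], a nontrivial knot with this property is hyperbolic. The knot $K_n$ is nontrivial whp, by [11] or by part (b). With Lemmas 2 and 3, this proves Theorem 1(a).

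## 7. Test cycles

**Lemma 12.** Let $f$ be a minimal map in case (B). Let $\Phi$ be an integral 1-cycle on the graph $K\cup A$ with multiplicities at most $L$, and let $U$ be a neighbourhood of its support. After the homotopy of Section 6, with $N$ sufficiently thin,
$$\sum_C|C\cdot\Phi|=O(L\beta).$$
Here $C$ ranges over the components of $f^{-1}(U)$, and $C\cdot\Phi$ is the algebraic intersection number.

*Proof.* Punctures contribute $O(L\beta)$. Write $\Phi(a)$ for the upward flow through a gap $a$, and $\Phi_r(c)$ for the flow out of a pin $r$ along a petal $c$. A vertex of sign $\epsilon$ and label $a$ contributes the charge $\epsilon\,\Phi(a)$.

Each assigned vertex gives half its charge to each of its rings. Consider a ring around a pin $r$ with petals $c,c_2$, and let $\epsilon$ be the sign of its end at $r^-$. It receives
$$\tfrac\epsilon2\big(\Phi(r^-)-\Phi(r^+)\big)=\tfrac\epsilon2\Phi_r(c)+\tfrac\epsilon2\Phi_r(c_2).$$
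It passes these two terms to its two tiles, which run along $c$ and $c_2$. In a standard tile the corners $r^-$ and $s^-$ are opposite, so they have the same sign. Also $\Phi_r(c)=-\Phi_s(c)$. Hence the tile receives total charge zero.

Nonzero charge moves only along paths mapped into $U$. So all charge cancels within components, except for $O(L)$ near each nonstandard tile. Apply Theorem 4. ∎

Split the heights into 100 consecutive *ranges* of size $n/100+O(1)$. Fix $0<\delta\le10^{-5}$. The two *windows* of a range are its lowest and its highest $\delta n+O(1)$ pins. Let $J$ be the angular interval of length $\delta$ centred at $\alpha=1/(4n)$, and put $J'=J+\frac12$.

**Lemma 13.** There are $\gamma,L>0$, depending only on $\delta$, such that whp each range has an integral cycle $\Phi$, with multiplicities at most $L$, consisting of:

- $M\ge\gamma n$ petals in $J$, running from the lower window to the upper;
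- $M$ petals in $J'$, running back;
- arcs of $A$ inside the windows.

*Proof.* Divide the windows into blocks of $b$ consecutive pins. Let $X$ and $Y$ be unions of at least a third of the lower and upper blocks, respectively. The exposure argument for (G1), using $\delta n/100$ disjoint petals, shows that each of $J,J'$ contains at least $2\gamma n$ petals joining $X$ to $Y$, except with probability $e^{-\gamma' n}$. Here $\gamma,\gamma'>0$ depend only on $\delta$. There are at most $2^{n/b}$ pairs $X,Y$, so for a large constant $b$ this holds whp for all of them.

Form a directed graph on the blocks from the petals joining the two windows, directed upward in $J$ and downward in $J'$. Remove directed cycles until none remains. Order the blocks so that all remaining edges point forward. Cut this order so that each part has at least a third of the lower blocks. One part has at least half the upper blocks. So the original graph had at least $2\gamma n$ edges pointing backward across the cut, and all were removed.

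Close up the removed cycles along $A$ inside the blocks. This gives $\Phi$, with $L=2b$. ∎

We also need linking numbers. A petal $c$ with angle $\theta_c$ and ends at heights $y_c<y'_c$ cuts off a rectangle in its page. The curve $\lambda$ crosses it, always in the same direction,
$$\nu(c)=\#\{j:\ \theta_j\in[\theta_c,\theta_c+\tfrac12),\ \ y_c\le h(j)<y_c'\}$$
times. Hence a cycle $\Phi$ avoiding $\infty$, with upward multiplicities $\Phi(c)$ on the petals, satisfies
$$\operatorname{lk}(\lambda,\Phi)=\pm\sum_c\Phi(c)\,\nu(c).\tag{1}$$

**Lemma 14** (compare [9]). Whp $|\operatorname{lk}(\lambda,K)|\le n^{1.01}$.

*Proof.* Put $e_{ij}=\mathbf 1[\theta_j-\theta_i\in[0,\frac12)]$ and $a_{ij}=e_{ij}-e_{i-1,j}$. The matrix $(a_{ij})$ has zero row and column sums. Write $s_{ij}=\operatorname{sgn}(h(j)-h(i))$ and $b_{ij}=a_{ij}-a_{ji}$. By (1),
$$\pm\operatorname{lk}(\lambda,K)=\sum_{i,j}a_{ij}\mathbf 1[h(j)\ge h(i)]=\tfrac12\sum_{i<j}b_{ij}s_{ij}+O(n).$$
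The last sum has mean zero. Terms with disjoint indices are uncorrelated, and $\mathbb E\,s_{ij}s_{ik}=\frac13$ for distinct $i,j,k$. So its variance is $\frac13\sum_i(\sum_jb_{ij})^2+O(n^2)=O(n^2)$. Apply Chebyshev's inequality. ∎

## 8. Crossing number

We prove the lower bound in Theorem 1(b). Take $\delta=10^{-5}$.

**A disc.** Realize a minimal diagram of $K$ nearly flat, push a copy slightly upward, and cone the copy vertically upward to $\infty$. This singular disc meets $K$ once per crossing. Its boundary is a parallel of $K$ with framing at most $\operatorname{cr}(K)$ in absolute value. Changing the framing by one costs one puncture. So $\lambda$ bounds a disc with at most $2\operatorname{cr}(K)+|\operatorname{lk}(\lambda,K)|$ punctures. By Lemma 14 we may apply Lemma 12 to a disc with
$$\beta\le2\operatorname{cr}(K)+2n^{1.01}.$$

**An unlink.** For each range take $\Phi$ and $M$ from Lemma 13. Let $U$ be a slight thickening of the union of:

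- the two windows on $A$;
- the four wedges with $\theta\in J\cup J'$, height in a window, and radius at most 2;
- the two columns with $\theta\in J\cup J'$, height between the windows, and radius in $[\frac12,2]$.

This is a solid torus. Its core $Q$ bounds a flat rectangle in the plane formed by the pages $\alpha$ and $\alpha+\frac12$. The cycle $\Phi$ is homologous to $MQ$ in $U$. The 100 solid tori are disjoint, as are the 100 rectangles. Let $\mu$ be the least number of intersections of a singular disc bounded by $\lambda$ with the union of the cores.

**Upper bound for $\mu$.** Each $U$ meets the cylinder of radius $1/4$ in four boxes. A box contains $M$ points of $\Phi$, one point of $Q$, and at most $3\delta n$ arcs of $\lambda$. Push these arcs out of the boxes, crossing each point at most once per arc. This moves $\lambda$ to a curve $\lambda'$ outside all the solid tori. For each range, the homotopy meets $\Phi$ at most $12\delta nM$ times and $Q$ at most $12\delta n$ times.

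Attach this homotopy to our disc. Each component $C$ of the preimage of $U$ is now a planar surface with boundary on $\partial U$, and $C\cdot\Phi=M\,(C\cdot Q)$. By Lemma 12,
$$\sum_C|C\cdot Q|\le O(\beta/n)+12\delta n .$$

The boundary of $C$ is homologous in $\partial U$ to $C\cdot Q$ meridians. Since $\pi_1(\partial U)$ is abelian, we can remap $C$, fixing its boundary, into the union of $\partial U$ and $|C\cdot Q|$ meridian discs, each used once. Do this for all components and all ranges, and then return from $\lambda'$ to $\lambda$. We obtain
$$\mu\le O(\beta/n)+2400\,\delta n=O(\beta/n)+0.024\,n.\tag{2}$$

**Lower bound for $\mu$.** Whp there is no non-crossing matching of $\lceil n/3\rceil$ pairs of indices in which matched indices have heights in the same range. Indeed, there are at most $3^n$ partial non-crossing matchings. Fix one and reveal its pairs in turn. Each lies within a range with conditional probability at most $0.031$. Finally $3^n(0.031)^{n/3}\to0$.

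Take a generic disc bounded by $\lambda$ that realizes $\mu$, and consider the preimage of the 100 rectangles. It consists of circles and disjoint arcs. The arcs end on $\lambda$ or at the $\mu$ intersection points, one arc end at each such point.

Each horizontal arc of $\lambda$ crosses the plane of the rectangles once, except for one that crosses twice. Those at heights between the two windows of a range cross its rectangle. So there are at least $(1-200\delta)n-O(1)$ arc ends on $\lambda$. The arcs with both ends on $\lambda$ give a non-crossing matching within ranges, so there are at most $n/3+O(1)$ of them. Therefore $\mu\ge0.3n$.

With (2), this gives $\beta=\Omega(n^2)$, and hence $\operatorname{cr}(K)=\Omega(n^2)$. Lemmas 2 and 3 complete the proof of Theorem 1(b). ∎

## 9. Genus

The points $(\theta_j,h(j)/n)$ form a uniformly random permutation on the $n\times n$ grid. We use the convergence of the empirical copula process for independent coordinates [12]. It states that
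$$D_n(x,y)=n^{-1/2}\big(\#\{j:\theta_j\le x,\ h(j)\le yn\}-nxy\big)$$
converges weakly, in the uniform norm on $[0,1]^2$, to a continuous centred Gaussian process with covariance $(x\wedge x'-xx')(y\wedge y'-yy')$.

**Lower bound.** Take $\Phi$ from Lemma 13 for the lowest range. A minimal genus Seifert surface gives a surface bounded by $\lambda$ with $|\operatorname{lk}(\lambda,K)|$ punctures. Lemma 12 with $U=S^3$ and Lemma 14 give
$$|\operatorname{lk}(\lambda,\Phi)|=O\big(L\,(g(K)+n^{1.01})\big).\tag{3}$$

Put $W_n=D_n(\frac12,\frac1{100})$, and let $\omega_n$ be the modulus of continuity of $D_n$ at scale $2\delta$. For a petal $c$ of $\Phi$,
$$\nu(c)=\tfrac12(y_c'-y_c)+\sqrt n\,\big(\pm W_n+O(\omega_n)\big)+O(1),$$
with sign $+$ in $J$ and $-$ in $J'$, and with absolute implied constants. Since $\Phi$ is a cycle, the total rise along its petals is cancelled by its arcs on $A$. Thus $\sum_c\Phi(c)(y'_c-y_c)=O(Ln)$. By (1),
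$$\pm\operatorname{lk}(\lambda,\Phi)=2M\sqrt n\,\big(W_n+O(\omega_n)\big)+O(Ln).$$

The variable $W_n$ converges to a nondegenerate Gaussian. Given $\varepsilon$, choose $\sigma>0$ so that $|W_n|\ge2\sigma$ with probability at least $1-\varepsilon/4$ for large $n$. Then choose $\delta$ so that the term $O(\omega_n)$ is at most $\sigma$ in absolute value with the same probability. On these events,
$$|\operatorname{lk}(\lambda,\Phi)|\ge2\gamma\sigma n^{3/2}-O(Ln).$$
By (3), $g(K)\ge n^{3/2}/C$ for a constant $C=C(\varepsilon)$.

**Upper bound.** Up to mirror image, $K$ has the $n\times n$ grid diagram with $X$-markings at $(\theta_j,h(j))$ and $O$-markings at $(\theta_{j-1},h(j))$. Its winding number at a point is, up to sign, the number of $X$'s minus the number of $O$'s below and to the left. Each set of markings is a uniformly random permutation. So the maximum absolute winding number $w_{\max}$ is at most $C'\sqrt n$ with probability at least $1-\varepsilon/4$, for a constant $C'=C'(\varepsilon)$.

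Knot Floer homology is computed from the grid complex [16]. There the Alexander grading of a generator is, up to signs, a sum of $n$ winding numbers, plus one eighth of a sum of $8n$ winding numbers, minus $(n-1)/2$. The genus is the top Alexander grading of knot Floer homology [17]. Hence $g(K)\le2n\,w_{\max}+n$, which is $O(n^{3/2})$ on this event.

With Lemmas 2 and 3, this proves Theorem 1(c). ∎
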